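# The Erdős–Volkmann ring problem is independent of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model of ZFC in which every subring of $\mathbb R$ has Hausdorff dimension $0$ or $1$. Under the continuum hypothesis there are subfields of every dimension. Hence Erdős's question whether rings or fields of intermediate dimension exist (Erdős Problem 1154) is independent of ZFC. The proof shows that Zimand's two-source method for increasing dimension can consistently be applied to arbitrary sets of reals.

## 1. Introduction

Write $\dim$ for Hausdorff dimension. Erdős and Volkmann [EV] constructed additive subgroups of $\mathbb R$ of every dimension in $[0,1]$. Erdős asked whether the same can be done with subrings or subfields [Er; Bl]. The best previous results are as follows.

- Edgar and Miller [EM] proved that an *analytic* subring has dimension $0$ or equals $\mathbb R$. Bourgain [B1] independently excluded Borel subrings of intermediate dimension.
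- Assuming the continuum hypothesis (CH), Mauldin [Mau], completing an argument of Davies, constructed subfields of every dimension. Wang [W2] showed that they can be coanalytic if $V=L$.
- Wang [W1] proved that subrings closed under binary interleaving have dimension $0$ or $1$.

These results leave open whether ZFC alone yields a ring of intermediate dimension. We show that it does not.

**Theorem 1.** *If ZFC is consistent, then so is ZFC together with the following statement. For every $\sigma\in(0,1)$ there is $c(\sigma)>0$ such that every set $A\subseteq\mathbb R$ with $\dim A=\sigma$ satisfies*
$$\dim(A+A\cdot A)\ge \sigma+c(\sigma).$$
*In particular, it is consistent that every subring of $\mathbb R$ has dimension $0$ or $1$.*

Together with [Mau], this shows that the existence of a subring, or of a subfield, of dimension strictly between $0$ and $1$ is independent of ZFC.

Theorem 1 follows from a general principle. An *$n$-cube* is a half-open dyadic cube of side $2^{-n}$, and an *$n$-set* is a union of $n$-cubes. For $X=[0,1)^d$ and $0<s\le d$, let $\mathcal M_s(X)$ be the set of Borel measures $\mu$ on $X$ with $\mu(I)\le \operatorname{side}(I)^s$ for every dyadic cube $I\subseteq X$.

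> **Two-source principle (TS).** Let $X=[0,1)^d$, $Y=[0,1)^e$, $0<s\le d$, $0<t\le e$ and $\eta>0$. Let $H_n\subseteq X\times Y$ be $n$-sets such that, for all large $n$,
> $$(\mu\times\nu)(H_n)\le 2^{-\eta n}\qquad\text{for all }\mu\in\mathcal M_s(X),\ \nu\in\mathcal M_t(Y).\tag{1}$$
> If $A\subseteq X$ and $B\subseteq Y$ are arbitrary sets with $\dim A>s$ and $\dim B>t$, then some point of $A\times B$ lies in only finitely many $H_n$.

**Theorem 2.** *If ZFC is consistent, then so is ZFC + TS.*

### Method

Zimand [Z] raises the dimension of two independent sequences using *regular tables*, in which each colour occupies a small part of every large rectangle. A counting argument shows that an independent pair cannot land in a small set of colours. He applies this on blocks of geometrically growing length.

Condition (1) is a weighted form of his regularity condition, and we also count block by block. The new difficulty is that arbitrary sets need not contain an independent pair. In Section 3 we iterate the counting argument, so that the dependence of a point $x$ on a whole family of points $y$ is absorbed, in each block, by boundedly many members of the family. The forcing in Sections 4–6 provides a small family in $B$ that always has a member escaping this bounded information.

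Passing to a bounded subfamily is the fingerprint idea of Kleitman and Winston [KW]. Our tree forcing is a variant of $\mathbf{PT}_{f,g}$ [BJ, §7.3], with a covering norm of the kind used in [CKM].

Besides standard facts about proper forcing, we use Bourgain's projection theorem, Marstrand's product inequality and Shelah's first preservation theorem. Each is stated where it is used. Logarithms are to base $2$.

## 2. TS implies the sum-product statement

Let $N_\delta$ denote the $\delta$-covering number. We use the following form of Bourgain's theorem [B2]; see [He, Theorem 1] or [Shm, Theorem 3.1].

**Projection theorem.** *Given $0<\alpha<2$ and $0<\kappa<1$, there is $\varepsilon>0$ such that the following holds for small $\delta$. Let $Z$ be a subset of the unit disc and $\rho$ a probability measure on $S^1$. Suppose that $N_\delta(Z)\ge\delta^{-\alpha+\varepsilon}$ and that, for $\delta\le r\le1$:*

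- *$N_\delta(Z\cap B(z,r))\le\delta^{-\varepsilon}r^\kappa N_\delta(Z)$ for every $z$;*
- *the $r$-neighbourhood of each line through $0$ has $\rho$-measure at most $\delta^{-\varepsilon}r^\kappa$.*

*Then every direction outside a set of $\rho$-measure at most $\delta^\varepsilon$ has the following property. For each $Z'\subseteq Z$ with $N_\delta(Z')\ge\delta^\varepsilon N_\delta(Z)$, the orthogonal projection of $Z'$ onto that direction has $\delta$-covering number at least $\delta^{-\alpha/2-\varepsilon}$.*

Assume TS, and let $\dim A=\sigma\in(0,1)$. Take $\varepsilon$ for $\alpha=2\sigma$ and $\kappa=\sigma/2$. Put
$$\eta=\min(\varepsilon/4,\sigma/2),\qquad s=\sigma-\eta,\qquad t=2\sigma-\eta,\qquad u=\sigma+\varepsilon/2 .$$
We show that $\dim(A+AA)\ge u$.

Choose $X=[m,m+1)$, with $m\in\mathbb Z$, such that $A'=A\cap X$ has dimension greater than $\sigma-\eta/2$. Let $Y=X^2$. Marstrand's inequality $\dim(A'\times A')\ge2\dim A'$ holds for arbitrary sets [Mar], so $\dim (A'\times A')>t$.

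Suppose that $\dim(A+AA)<u$. Then there are sets $G_n$, each a union of at most $2^{un}$ dyadic intervals of length $2^{-n}$, such that every point of $A+AA$ lies in infinitely many $G_n$. Let $H_n$ be the union of the $n$-cubes of $X\times Y$ that meet
$$\{(x,y_1,y_2):y_1+xy_2\in G_n\}.$$
Every point of $A'\times(A'\times A')$ lies in infinitely many $H_n$. By TS, translated to $X\times Y$, there are arbitrarily small $\delta=2^{-n}$ and measures $\mu\in\mathcal M_s(X)$, $\nu\in\mathcal M_t(Y)$ with $(\mu\times\nu)(H_n)>\delta^\eta$.

The $n$-cubes of $Y$ of mass at most $\delta^3$ have total mass at most $\delta$. Sort the others into $3n$ classes, with masses in ranges $(w/2,w]$. For large $n$, the union $P$ of one class satisfies
$$(\mu\times\nu)(H_n\cap(X\times P))\ge2\delta^{2\eta}.$$
Let $Z$ be the set of centres of the cubes in that class. Then $\delta^{2\eta}\le w|Z|\le2$ and $w\le2\delta^t$. Consequently
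$$|Z|\ge\tfrac12\delta^{-2\sigma+3\eta},\qquad |Z\cap B(z,r)|=O(r^t/w)=O(\delta^{-2\eta}r^t|Z|)\quad(\delta\le r\le1).$$

Let $\Theta$ be the set of $x$ with $\nu\{y\in P:(x,y)\in H_n\}\ge\delta^{2\eta}$. Then $\mu(\Theta)\ge\delta^{2\eta}$. For $x\in\Theta$, the set $Z_x=\{z\in Z:(x,z)\in H_n\}$ has at least $\delta^{2\eta}|Z|/2$ points. Its image under $z\mapsto z_1+xz_2$ lies within $O(\delta)$ of $G_n$, and so has covering number $O(\delta^{-u})$.

Let $\rho$ be the image of the normalized measure $\mu|_\Theta$ under the map sending $x$ to the direction of $(1,x)$. It gives mass $O(\delta^{-2\eta}r^s)$ to the $r$-neighbourhood of any line through $0$. Since $3\eta<\varepsilon$ and $s,t\ge\kappa$, the projection theorem applies after a fixed similarity moves $Y$ into the unit disc. It gives $\delta^{-\sigma-\varepsilon}=O(\delta^{-u})$, which is false for small $\delta$.

Thus $c(\sigma)=\varepsilon/2$ works. A subring $A$ contains $A+AA$, so Theorem 1 follows from Theorem 2.

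## 3. Two combinatorial hypotheses that imply TS

### 3.1. Capacity

For a finite union $E$ of dyadic cubes in $X$, put
$$\operatorname{cap}_s(E)=\sup\{\mu(E):\mu\in\mathcal M_s(X)\}.$$
This is subadditive. For an $n$-set it equals the least value of $\sum\operatorname{side}(I)^s$ over covers by dyadic cubes of side at least $2^{-n}$. This is the finite Frostman lemma: inside a cube $I$, both quantities are the minimum of $\operatorname{side}(I)^s$ and the sum of the values for the children of $I$. Hence
$$\sum_j\operatorname{cap}_s(E_j)<\infty\quad\Longrightarrow\quad\dim\big(\limsup_j E_j\big)\le s.\tag{2}$$

The measures induced by $\mathcal M_s(X)$ on the finite set of $n$-cubes form a compact convex set, closed under restriction to subsets.

### 3.2. The counting lemma

**Lemma 3.** *Let $P,P'$ be finite sets. Let $\mathcal M$ be a compact convex set of measures on $P$, closed under restriction, and let $\mathcal N$ be a set of measures on $P'$. Let $0<\gamma<1$, and let $C$ be a positive integer with $\gamma^C|P|<1$. Suppose that $H\subseteq P\times P'$ satisfies $(\mu\times\nu)(H)\le\gamma^3$ for all $\mu\in\mathcal M$ and $\nu\in\mathcal N$.*

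*Then to each sequence $v$ in $P'$ of length less than $C$ one can assign sets $E(v)\subseteq P$ and $D(v)\subseteq P'$ such that:*

*(a) $\mu(E(v))\le\gamma$ and $\nu(D(v))\le\gamma$ for all $\mu\in\mathcal M$ and $\nu\in\mathcal N$;*

*(b) if $(x,y_u)\in H$ and $y_u\notin D(y_1,\dots,y_{u-1})$ for $u=1,\dots,C$, then $x\in E(y_1,\dots,y_{u-1})$ for some $u\le C$.*

*Proof.* The set
$$K=\{b\mu:b\ge0,\ \mu\in\mathcal M,\ \mu(P)\ge\gamma\}\cup\{0\}$$
is a closed convex cone. Every $\lambda\in K$ satisfies $(\lambda\times\nu)(H)\le\gamma^2\lambda(P)$ for $\nu\in\mathcal N$.

Given $Z\subseteq P$, choose $\lambda\in K$ of greatest mass among those dominated by the counting measure of $Z$. Put $E=\{x\in Z:\lambda(\{x\})<1\}$. If some $\mu\in\mathcal M$ had $\mu(E)\ge\gamma$, we could add a small multiple of $\mu|_E$ to $\lambda$. So $\mu(E)<\gamma$ for all $\mu\in\mathcal M$.

Put
$$Z_y=\{x\in Z\setminus E:(x,y)\in H\},\qquad D=\{y:|Z_y|>\gamma|Z|\}.$$
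Then $\gamma|Z|\nu(D)\le(\lambda\times\nu)(H)\le\gamma^2|Z|$, so $\nu(D)\le\gamma$. If $Z$ is empty, then $D$ is empty too.

Start with $Z(\emptyset)=P$. Obtain $E(v)$ and $D(v)$ from $Z(v)$ in this way, and put $Z(v^\frown y)=Z(v)_y$. If (b) failed, $x$ would belong to $Z(y_1,\dots,y_C)$. But that set has at most $\gamma^C|P|<1$ elements. ∎

### 3.3. Schemes and tests

For integers $k,c\ge1$, define
$$L_0=16,\qquad L_k=2^{L_{k-1}^{\,k}},\qquad a_k(c)=2^{L_{k-1}^{\,c}} .$$
We use the following inequalities without comment:
$$a_k(c)^2\le a_k(c+1),\qquad (k+1)2^k\le a_k(1),\qquad L_{k-1}^{k+1}\le a_k(1)\le L_k .$$
For fixed $c$ we have $a_k(c)=L_k^{o(1)}$.

For a family $\mathcal B$ of sets, $\mathcal B[r]$ denotes the family of unions of at most $r$ members of $\mathcal B$, including the empty union.

Let $\operatorname{cl}$ be an inclusion-preserving map from finite subsets of $Y$ to subsets of $Y$. No other closure axiom is assumed. A sequence $y_1,\dots,y_l$ is *$\operatorname{cl}$-free* if $y_u\notin\operatorname{cl}(\{y_1,\dots,y_{u-1}\})$ for all $u$. Subsequences of free sequences are free.

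Fix $Y=[0,1)^e$ and $0<t\le e$. A **scheme** consists of the following data, for $i\ge0$ and $k\ge1$:

- positive integers $C_i$;
- families $\mathcal B^i_k$ of $(\log L_{k+1})$-sets in $Y$, increasing with $i$;
- inclusion-preserving maps $\operatorname{cl}^i_k$ as above, where $\operatorname{cl}^i_k(F)$ depends only on which $(\log L_{k+1})$-cubes meet $F$.

These must satisfy:

**(S1)** $|\mathcal B_k^i|\le L_{k+1}^{C_i}$, and $\operatorname{cap}_t(D)\le L_k^{-1/C_i}$ for all $D\in\mathcal B^i_k$.

**(S2)** $\operatorname{cl}^i_k(F)\in\mathcal B_k^{i+1}\big[a_k(1)(|F|+1)^{C_i}\big]$.

**(S3)** No member of $\mathcal B^i_k$ contains a $\operatorname{cl}^i_k$-free sequence of length $C_i$.

A scheme is coded by a real, and these conditions are absolute.

A **test of type $(i,c)$** is a sequence $U=(U_k)_{k\ge1}$ with $U_k\in\mathcal B^i_k[a_k(c)]$. A point **avoids** $U$ if it lies in only finitely many $U_k$. Finite termwise unions of tests are tests.

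By (S1), every test has $\sum_k\operatorname{cap}_t(U_k)<\infty$. So (2) gives:
$$\text{if }\dim B>t,\text{ then any countably many tests are avoided by a single point of }B.\tag{3}$$

Our two hypotheses are the following.

**(P1)** For every $Z\subseteq2^\omega$ of size at most $\aleph_1$, there are sets $S(n)\subseteq\{0,1\}^n$ with $|S(n)|\le2^{o(n)}$ such that each $z\in Z$ has $z{\restriction}n\in S(n)$ for all large $n$.

**(P2)** For all $Y$ and $t$, every scheme, and every $B\subseteq Y$ with $\dim B>t$, there is $B_0\subseteq B$ of size at most $\aleph_1$ such that every test is avoided by some point of $B_0$.

**Proposition 4.** *(P1) and (P2) together imply TS.*

*Proof.* Let $H_n,A,B$ be as in TS. Group the scales into blocks by putting
$$H^j=\bigcup_{2^{j-1}<n\le2^j}H_n,\qquad\gamma_j=2^{-\eta2^j/8}.$$
By (1), for large $j$ we have $(\mu\times\nu)(H^j)\le\gamma_j^3$ for all $\mu\in\mathcal M_s(X)$ and $\nu\in\mathcal M_t(Y)$. We consider only such $j$.

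Apply Lemma 3 to $H^j$, with $P$ and $P'$ the sets of $2^j$-cubes of $X$ and $Y$. The constant $C$ can be chosen independently of $j$. We obtain $2^j$-sets $E_j(v)\subseteq X$ and $D_j(v)\subseteq Y$ with
$$\operatorname{cap}_s(E_j(v))\le\gamma_j,\qquad \operatorname{cap}_t(D_j(v))\le\gamma_j.$$

*Constructing a scheme.* Let $\mathcal D_j^0$ consist of all the sets $D_j(v)$. We define families $\mathcal D^i_j$ of $2^j$-sets, of size $2^{O_i(2^j)}$, whose members have $t$-capacity at most $\gamma_j^{3^{-i}}$.

Given $\mathcal D^i_j$, apply Lemma 3 with the following data:

- $P=\mathcal D^i_j$, and $\mathcal M$ is the set of all measures on $P$ of mass at most $1$;
- $P'$ is the set of $2^j$-cubes of $Y$, and $\mathcal N$ is induced by $\mathcal M_t(Y)$;
- $H=\{(D,I):I\subseteq D\}$ and $\gamma=\gamma_j^{3^{-i-1}}$.

The length bound $C_i'$ can again be chosen independently of $j$. The exceptional sets $E(v)$ are empty, since $\mathcal M$ contains all point masses. Call the other sets $D^i_j(v)$, and add them to $\mathcal D^i_j$ to form $\mathcal D_j^{i+1}$. The stated bounds hold for $i+1$.

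Let $J_k$ be the set of $j$ with $\log L_k\le2^j<\log L_{k+1}$. Then $|J_k|\le(k+1)L_{k-1}^k+1\le a_k(1)$. Put
$$\mathcal B^i_k=\bigcup_{j\in J_k}\mathcal D^i_j,\qquad \operatorname{cl}^i_k(F)=\bigcup_{j\in J_k}\ \bigcup_v D^i_j(v),$$
where $v$ ranges over sequences of fewer than $C_i'$ many $2^j$-cubes that meet $F$. For sufficiently large $C_i$, conditions (S1) and (S2) follow from the bounds above. Condition (S3) follows from Lemma 3(b), because the exceptional sets are empty.

*Choosing $x$.* Take $B_0\subseteq B$ from (P2). Apply (P1) to the interleaved binary expansions of the points of $B_0$. This gives families $S_j$ of $2^j$-cubes, with $|S_j|\le2^{o(2^j)}$, such that each $y\in B_0$ lies in a cube of $S_j$ for all large $j$.

Let $E_j$ be the union of the sets $E_j(v)$ over sequences $v$ from $S_j$. Then $\operatorname{cap}_s(E_j)\le(|S_j|+1)^C\gamma_j$, which is summable. By (2), there are $x\in A$ and $j_0$ with $x\notin E_j$ for all $j\ge j_0$.

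*Choosing $y$.* For $j\ge j_0$, let $S_j(x)=\{I\in S_j:\{x\}\times I\subseteq H^j\}$. Choose $I_1,I_2,\ldots\in S_j(x)$ for as long as possible, with $I_u$ outside $D_j(I_1,\dots,I_{u-1})$. Since $x\notin E_j$, Lemma 3(b) shows that the process stops at a sequence $v_j$ of length less than $C$. Thus every cube of $S_j(x)$ is contained in $D_j(v_j)$.

The sets
$$U_k=\bigcup\{D_j(v_j):j\in J_k,\ j\ge j_0\}$$
form a test. Choose $y\in B_0$ avoiding it. For large $j$, the $2^j$-cube containing $y$ belongs to $S_j$ but not to $S_j(x)$. Hence $(x,y)\notin H^j$ for all large $j$. ∎

It remains to force (P1) and (P2).

## 4. A tree forcing

### 4.1. Definition

Fix a parity $\pi\in\{0,1\}$ and a nondecreasing unbounded integer function $\varphi$ with $1\le\varphi(k)\le k$. A **level** is an integer $k\ge2$ of parity $\pi$. For each level, put
$$\Sigma_k=\{0,1\}^{L_k^{\varphi(k)}},\qquad\mathcal S_k=\{S\subseteq\Sigma_k:|S|\le a_k(\varphi(k))\}.$$

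For $\mathcal C\subseteq\mathcal S_k$, the **norm** $\|\mathcal C\|$ is the least size of a subset of $\Sigma_k$ contained in no member of $\mathcal C$. The norm is monotone and vanishes only for the empty family. Directly from the definition,
$$\|\mathcal S_k\|>a_k(\varphi(k)),\qquad \|\mathcal C\cup\mathcal C'\|\le\|\mathcal C\|+\|\mathcal C'\|,\qquad\|\{S\in\mathcal C:z\in S\}\|\ge\|\mathcal C\|-1\tag{4}$$
for every $z\in\Sigma_k$.

A *node of level $k$* is a sequence $(S_j)$, indexed by the levels $j<k$, with $S_j\in\mathcal S_j$. Its successors are obtained by appending an element of $\mathcal S_k$, and they have level $k+2$. Since $\log|\mathcal S_j|\le L_j^{\varphi(j)+2}$,
$$\text{there are at most }a_{k-1}(\varphi(k-1)+3)\text{ nodes of level }k.\tag{5}$$

In a tree of nodes, the norm of a node $\tau$ is the norm of $\{S:\tau^\frown S\text{ is in the tree}\}$. In a bound on the norm of a node, $k$ always denotes its level.

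A **condition** of $\mathbb T(\varphi,\pi)$ is a nonempty tree $r$ of nodes, without terminal nodes, such that for each $c$ all but finitely many nodes have norm at least $a_k(c)$. Conditions are ordered by inclusion. We write $r_\tau$ for the subtree of nodes comparable with $\tau$. We write $r'\le_m r$ if $r'\subseteq r$ and the two trees have the same nodes of level at most $m$.

We use *fusion* in the following form. Suppose that $m_0<m_1<\cdots$ are levels, that $r_{n+1}\le_{m_n}r_n$, and that all nodes of $r_{n+1}$ of level at least $m_n$ have norm at least $a_k(c_n)$, where $c_n\to\infty$. Then $\bigcap_n r_n$ is a condition.

Let $(S_k)$ be the generic branch. The last inequality in (4) and a density argument give:
$$\text{every ground-model }z\in2^\omega\text{ has }z{\restriction}L_k^{\varphi(k)}\in S_k\text{ at all large levels }k.\tag{6}$$

### 4.2. Reading tests

Fix a scheme. In this section, a *test name* is a name forced to be a test of one fixed type. A condition $r$ **reads** a test name $\dot W$ **above** the level $m$ if, for every $\tau\in r$ of level $k\ge m$, the condition $r_\tau$ decides $\dot W_1,\dots,\dot W_{k-2}$.

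**Lemma 5.** *Let $r$ be a condition, $O$ an open dense set, $\dot W$ a test name and $c\ge1$. For every sufficiently large level $m$ there is $r'\le_m r$ such that:*

*(a) all nodes of $r'$ of level at least $m$ have norm at least $a_k(c)$;*

*(b) for some level, $r'_\tau\in O$ for all $\tau\in r'$ of that level;*

*(c) $r'$ reads $\dot W$ above $m$.*

*Proof.* We first obtain (a) and (b). Take $m$ so large that all norms in $r$ from level $m$ on are at least $2a_k(c)$. Call a node $\tau\in r$ of level at least $m$ *good* if some $q\le r_\tau$ satisfies (b) and has norm at least $a_k(c)$ at $\tau$ and at every node above it. Otherwise call it *bad*.

If the good successors of $\tau$ have norm at least $a_k(c)$, then the union of their finitely many witnesses shows that $\tau$ is good. So, by (4), the bad successors of a bad node carry at least half of its norm.

If some $\tau$ were bad, we could therefore form a condition below $r_\tau$ whose nodes above $\tau$ are all bad. Extend it to $q\in O$. Any sufficiently high node $\tau'\in q$ is good, as witnessed by $q_{\tau'}$, which is a contradiction. So all nodes of level $m$ are good, and the union of their witnesses satisfies (a) and (b).

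For (c), we count possible values. By (S1), for large $j$ there are at most $2^{L_j^{j+2}}$ possible values of $\dot W_j$. We may therefore take $m$ so large that, for $k\ge m$, the tuple $(\dot W_1,\dots,\dot W_{k-2})$ has at most $2^{L_{k-1}}=a_k(1)$ possible values.

Apply the first part to $O$ with $c+1$ in place of $c$. Then apply it, with increasing levels and constants, to the open dense sets deciding $\dot W_1,\dot W_2,\dots$. Fusion gives $r^*\le_m r$ satisfying (b), and (a) with $c+1$. Moreover, each $\dot W_j$ is decided by $r^*_\tau$ for all $\tau$ of some level.

Fix $M$. Start at a level above $M$ where $\dot W_1,\dots,\dot W_M$ are decided, and work downwards to level $m$. At a node of level $k$, partition the successors according to the values that their already pruned subtrees give to $\dot W_j$ for $j\le\min(k-2,M)$. Keep a class of greatest norm. By (4), this divides each norm by at most $a_k(1)$. Call the resulting condition $r^M$.

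The trees are finitely branching, so a subsequence of the $r^M$ converges level by level to a tree $r'$. Its norms are at least those in $r^*$ divided by $a_k(1)$. Hence it is a condition satisfying (a) and (b).

Let $\tau\in r'$ have level $k\ge m$. Choose a level $k'\ge k$ at which $r^*$ decides $\dot W_1,\dots,\dot W_{k-2}$. For some $M\ge k$, the trees $r'$ and $r^M$ agree up to level $k'$. Thus all extensions of $\tau$ in $r'$ of level $k'$ give the same values. This proves (c). ∎

Parts (a) and (b), with fusion over the open dense sets of a countable model, show that $\mathbb T(\varphi,\pi)$ is proper.

Also, if $r'$ is as in the lemma and $\tau\in r'$ has level $m$, then $r'_\tau$ reads $\dot W$ above every level. So conditions that read $\dot W$ above every level are dense.

### 4.3. Keeping a point out of new tests

A **$\varphi$-test of type $(i,c)$** is a sequence $T$ with $T_k\in\mathcal B^i_k[a_k(\varphi(k)+c)]$. Avoidance is defined as for tests.

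**Lemma 6.** *For each type $(i,c)$ there is $c'$, independent of $\varphi$, with the following property. Suppose that $r$ reads a test name $\dot W$ of type $(i,c)$ above $m$. Then there is a $\varphi$-test $T$ of type $(i+1,c')$ such that, whenever $\tau\in r$ has level $k\ge m$ and $y\notin T_{k-1}\cup T_k$, the family*
$$\{S:\tau^\frown S\in r\text{ and } r_{\tau^\frown S}\Vdash y\notin\dot W_{k-1}\cup\dot W_k\}\tag{7}$$
*has norm at least $1/a_k(c')$ times the norm of $\tau$.*

*Proof.* Write $\operatorname{cl}_k=\operatorname{cl}^i_k$ and $b_k=C_ia_k(c)$. By (S3) and the pigeonhole principle, no possible value of $\dot W_k$ contains a $\operatorname{cl}_k$-free sequence of length $b_k$.

Fix $\tau\in r$ of level $k\ge m$. Each successor $\tau^\frown S$ decides values $W_{k-1}(S)$ and $W_k(S)$. Let $\Delta$ be the set of $y$ for which (7) has less than $1/b_k^2$ times the norm of $\tau$. By subadditivity of the norm,
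$$\text{any set of at most }b_k^2\text{ points of }\Delta\text{ lies in }W_{k-1}(S)\cup W_k(S)\text{ for a single }S.\tag{8}$$

Choose, for as long as possible, $\operatorname{cl}_{k-1}$-free sequences $F_1,F_2,\dots$ in $\Delta$, each of length $b_{k-1}$, with $F_u$ disjoint from $\operatorname{cl}_k(F_1\cup\dots\cup F_{u-1})$.

Suppose that we could choose $b_k$ of them. By (8), they would all lie in one set $W_{k-1}(S)\cup W_k(S)$. Each $F_u$ contains a point $y_u\notin W_{k-1}(S)$. Then $y_1,\dots,y_{b_k}$ would be a $\operatorname{cl}_k$-free sequence in $W_k(S)$, which is impossible.

So the process stops. The union $F$ of the chosen sequences has at most $b_k^2$ points, and $\Delta\setminus\operatorname{cl}_k(F)$ contains no $\operatorname{cl}_{k-1}$-free sequence of length $b_{k-1}$. Let $F'$ be a longest $\operatorname{cl}_{k-1}$-free sequence in that set. Then
$$|F'|<b_{k-1},\qquad\Delta\subseteq\operatorname{cl}_{k-1}(F')\cup\operatorname{cl}_k(F).$$
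By (S2), these two sets belong to $\mathcal B^{i+1}_{k-1}[a_{k-1}(c_1)]$ and $\mathcal B_k^{i+1}[a_k(c_1)]$ respectively, where $c_1$ depends only on $C_i$ and $c$.

Let $T_{k-1}$ and $T_k$ be the respective unions of these sets over all $\tau\in r$ of level $k$. Let $T_l=\emptyset$ for $l<m-1$. By (5), $T$ is a $\varphi$-test of type $(i+1,c_1+4)$. Take $c'\ge c_1+4$ large enough that $b_k^2\le a_k(c')$ for all $k$. ∎

From now on, $N$ denotes a countable elementary submodel of a sufficiently large $H(\chi)$ that contains the scheme and the forcing under discussion. We say that $y$ **covers** $N$ if it avoids every test in $N$.

**Lemma 7.** *Let $r,\dot W,m,T$ be as in Lemma 6, with $\varphi,r,\dot W\in N$. Suppose that $y$ avoids every $\varphi$-test in $N$, and that $y\notin T_k$ for all $k\ge m-1$. Then some $N$-generic $q\le r$ forces that $y$ covers $N[G]$ and that $y\notin\dot W_k$ for all $k\ge m-1$.*

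*Proof.* Enumerate the open dense sets in $N$ as $O_n$, and the test names in $N$ as $\dot U^n$. Every test in $N[G]$ is the value of some $\dot U^n$. Put $\dot W^n=\dot W\cup\dot U^0\cup\dots\cup\dot U^n$, termwise. Let $c_n$ be the constant of Lemma 6 for its type.

We construct conditions $r_n\in N$, starting with $r_0=r$. Given $r_n$, work in $N$. For every large level $u$, choose $r^u\le_u r_n$ by Lemma 5, applied to $O_n$, $\dot W^n$ and the constant $c_n+n+1$. Let $T^u$ be the $\varphi$-test given by Lemma 6 for $r^u$, $\dot W^n$ and $u$.

The $T^u$ all have the same type. Therefore $\big(\bigcup_{u\le k+1}T^u_k\big)_k$ is a $\varphi$-test in $N$, and $y$ avoids it. So we can choose a level $u=m_n$, larger than $m$ and all earlier choices, such that $y\notin T^u_k$ for every $k\ge u-1$. Put $r_{n+1}=r^u$.

Let $r_\infty=\bigcap_n r_n$. This is a condition by fusion. It is $N$-generic by Lemma 5(b), since each $(r_{n+1})_\tau$ belongs to $N$.

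Prune $r_\infty$ as follows.

- At nodes of level $k\in[m,m_0)$, keep the successors in (7) for $r$ and $\dot W$.
- At nodes of level $k\in[m_n,m_{n+1})$, keep the successors in (7) for $r_{n+1}$ and $\dot W^n$.

In these ranges, the successor sets of $r_\infty$ are those of $r$ and $r_{n+1}$ respectively. So Lemma 6 shows that all the retained families are nonempty. In the second case their norms are at least
$$a_k(c_n+n+1)/a_k(c_n)\ge a_k(c_n+n).$$
The pruned tree $q$ is therefore a condition. It forces $y\notin\dot W_k$ for $k\ge m-1$, and $y\notin\dot U^n_k$ for $k\ge m_n-1$. ∎

## 5. Preservation

### 5.1. The iteration theorem

We use Shelah's first preservation theorem [Sh, XVIII §3], in the form proved by Goldstern and Kellner [GK, Definition 2.1 and Theorem 2.4]. As usual, it is applied relative to a fixed real parameter, here the scheme, which belongs to all the models $N$.

Let $R_n$ be increasing arithmetical relations on $\omega^\omega$, with union $R$. Assume that:

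- the domain $\mathcal F$ of $R$ is closed;
- each set $\{f:f\,R_n\,y\}$ is closed;
- every countable $N$ is covered by some $y$, meaning that $f\,R\,y$ for all $f\in N\cap\mathcal F$.

Let $\dot f_1,\dots,\dot f_l$ be names for elements of $\mathcal F$. Reals $f_1^*,\dots,f_l^*$ *interpret* these names under $p$ if there are conditions $p\ge p^0\ge p^1\ge\cdots$ such that $p^j$ forces $\dot f_u{\restriction}j=f^*_u{\restriction}j$ for all $u$.

A forcing is **preserving** if the following holds whenever $y$ covers $N$ and $N$ contains $p$, such names, and an interpretation of them under $p$. There is an $N$-generic $q\le p$ forcing that $y$ covers $N[G]$, and that $f_u^*\,R_n\,y$ implies $\dot f_u\,R_n\,y$ for all $u$ and $n$.

**Preservation theorem.** *A countable support iteration of proper preserving forcings has a dense subforcing that is preserving.*

For our application, code a test $U$ by $f\in\omega^\omega$, where $f(0)$ gives its type and $f(k)$ gives $U_k$. These codes form a closed set. Code points of $Y$ by their sequences of dyadic digits. We allow every digit sequence as a point. This changes nothing above, since only the cubes containing a point were used. Define
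$$U\,R_n\,y\iff y\notin U_k\text{ for all }k\ge n.$$
The three assumptions hold. In particular, Lebesgue measure belongs to $\mathcal M_t(Y)$, so almost every point avoids any given test. The two meanings of "covers" agree.

### 5.2. The iterand

Lemma 7 assumes that $y$ avoids $\varphi$-tests, which can be larger than tests. We arrange this by first adding a very slowly growing $\varphi$.

Let $\mathbb M$ be Mathias forcing, with generic set $g=\{g_1<g_2<\cdots\}$. An extension is *pure* if it has the same stem. We use these standard facts [BJ, §7.4].

**(M1)** A name for an element of a finite set can be decided by a pure extension.

**(M2)** Given a name $\dot f$ for an element of a product of finite sets, every condition has a pure extension forcing $\dot f(k)\in I_k$ for all $k$, where $(I_k)$ is in the ground model and $|I_k|\le2^k$.

**(M3)** Every condition in $N$ has an $N$-generic pure extension.

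**(M4)** The function $h\mapsto g_h$ eventually dominates every ground-model function.

Put $\dot\varphi(k)=\max(1,|g\cap\{0,\dots,k-1\}|)$. Note that $\dot\varphi(k)=h\ge2$ implies $k>g_h$. Define
$$\mathbb A_\pi=\mathbb M*\dot{\mathbb T}(\dot\varphi,\pi).$$
This forcing is proper, and its definition does not involve the scheme.

**Proposition 8.** *For every scheme, $\mathbb A_\pi$ is preserving.*

*Proof.* Let $y$ cover $N$.

**Step 1.** Let $\dot T$ be an $\mathbb M$-name for a $\dot\varphi$-test of type $(i,c)$. Every Mathias condition has a pure extension for which there is a ground-model sequence of tests $Z^h$, of types $(i,h+c+1)$, such that the extension forces
$$\dot T_k\subseteq Z_k^{\dot\varphi(k)}\quad\text{for all }k.\tag{9}$$
Indeed, apply (M2) to $\dot T$, and let $Z^h_k$ be the union of those members of $I_k$ that belong to $\mathcal B^i_k[a_k(h+c)]$.

**Step 2.** *Every $N$-generic Mathias condition forces that $y$ avoids all $\dot\varphi$-tests in $N[g]$.*

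By Step 1 and genericity, each such $\dot\varphi$-test satisfies (9) for some sequence $(Z^h)_h\in N$. In the ground model, choose $k_h$ with $y\notin Z^h_k$ for all $k\ge k_h$. By (M4), $g_h\ge k_h$ for large $h$. Hence $k\ge k_{\dot\varphi(k)}$ for large $k$, and (9) gives the claim.

**Step 3.** Suppose we are given, in $N$, finitely many names for tests and an interpretation of them. By elementarity, take a witnessing sequence $(p^j)\in N$. The condition $p^1$ decides the types of the tests. Let $\dot W$ name their termwise union if $p^1\in G$, and the empty test otherwise. This name has a fixed type.

It suffices to find $j\ge1$ and an $N$-generic condition below $p^j$ forcing
$$y\text{ covers }N[G],\qquad y\notin\dot W_k\ \text{ for all }k\ge j.\tag{10}$$
This is enough because, at coordinates below $j$, the condition $p^j$ makes the names agree with their interpretations.

Work in $N$. For each $j\ge1$, choose $p^j\ge p^{j,1}\ge p^{j,2}\ge\cdots$, all with the same Mathias stem, such that $p^{j,k}$ decides $\dot W_k$, with value $W^j_k$. To do this, first strengthen the tree coordinate so that the value is given by an $\mathbb M$-name, and then use (M1).

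The sequence $\big(\bigcup_{j\le k}W^j_k\big)_k$ is a test in $N$. We can therefore fix $j$ such that
$$y\notin W^j_k\quad\text{for all }k\ge j.\tag{11}$$
Let $b$ be the size of the Mathias stem of $p^j$.

**Step 4.** Again work in $N$. For each level $m$, strengthen the tree coordinate of $p^{j,m}$ to a name $\dot r^m$ for a condition that reads $\dot W$ above every level. This is possible by the remark after Lemma 5. Let $\dot T^m$ name the $\dot\varphi$-test given by Lemma 6 for $\dot r^m$, $\dot W$ and $m$. Its type does not depend on $m$.

By Step 1, the Mathias coordinate of $p^{j,m}$ has a pure extension $p_m$ forcing $\dot T^m_k\subseteq Z_k^{m,\dot\varphi(k)}$ for all $k$. Here $Z^{m,h}$ is a test whose type does not depend on $m$.

For each $h$, the sequence $\big(\bigcup_{m\le k+1}Z^{m,h}_k\big)_k$ is a test in $N$. Now, outside $N$, choose $k_h$ such that
$$y\notin Z^{m,h}_k\quad\text{whenever }k\ge\max(k_h,m-1).$$

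Fix a level $m$ with $m-1\ge k_h$ for all $h\le b+1$. By (M3), take an $N$-generic pure extension $p'$ of $p_m$. Thin out its infinite part so that it forces $g_h\ge k_h$ for all $h>b$.

Then $p'$ forces $k\ge k_{\dot\varphi(k)}$ for all $k\ge m-1$. This follows from the choice of $m$ when $\dot\varphi(k)\le b+1$, and from the thinning otherwise. So $p'$ forces $y\notin\dot T^m_k$ for all $k\ge m-1$.

Together with Step 2, this verifies the hypotheses of Lemma 7 for $N[g]$ in the Mathias extension. Let $\dot q\le\dot r^m$ name the condition provided by that lemma. Then $(p',\dot q)$ is $N$-generic and forces that $y$ covers $N[G]$. It also forces $y\notin\dot W_k$ for $k\ge m-1$. For $j\le k<m-1$, the same follows from (11), since $(p',\dot q)\le p^{j,m}$. This proves (10). ∎

## 6. The model

Start with a model $V$ of GCH. Let $(\mathbb P_\alpha)_{\alpha\le\omega_2}$ be the countable support iteration that uses $\mathbb A_0$ at even stages and $\mathbb A_1$ at odd stages. Let $G$ be generic, and write $V_\alpha=V[G_\alpha]$.

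Mathias forcing and the tree forcings are proper and have size continuum. So the standard facts about such iterations apply [Sh; BJ]:

- $\mathbb P_{\omega_2}$ is proper and has the $\aleph_2$-chain condition.
- $V_\alpha$ satisfies CH for $\alpha<\omega_2$.
- No new reals appear at stages of uncountable cofinality.
- Over $V_\alpha$, the remaining forcing is equivalent to a countable support iteration of the remaining iterands.

We show that $V[G]$ satisfies (P1) and (P2).

**Proof of (P1).** A set $Z\subseteq2^\omega$ of size at most $\aleph_1$ is contained in $V_\alpha$ for some even $\alpha<\omega_2$. For $u=0,1,2$, let $\varphi_u$ and $(S^u_k)$ be the objects added at stage $\alpha+u$. The levels are even for $u=0,2$ and odd for $u=1$. Put
$$K_u(k)=\big[L_{k-1}^{\varphi_u(k)+1},\ L_k^{\varphi_u(k)}\big].$$

For $n\in K_u(k)$, the number of length-$n$ prefixes of members of $S_k^u$ is at most
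$$a_k(\varphi_u(k))\le2^{n/L_{k-1}}.$$
By (6), for each $z\in Z$ these prefixes include $z{\restriction}n$ once $k$ is large.

By (M4), $\varphi_{u+1}(k+1)+1\le\varphi_u(k)$ for $u=0,1$ and all large $k$. Also $L_{k-1}^{k+1}\le L_k$. Therefore, for large even $k$,
$$[L_k,L_{k+2}]\subseteq K_0(k)\cup K_1(k+1)\cup K_2(k+2).$$
For each large $n$, choose one of these intervals containing $n$, and let $S(n)$ be the corresponding set of prefixes. Then $|S(n)|\le2^{o(n)}$, as required. ∎

**Proof of (P2).** Fix, in $V[G]$, a scheme and a set $B\subseteq Y$ with $\dim B>t$. We first find $\alpha<\omega_2$ such that:

1. the scheme and $B_0=B\cap V_\alpha$ belong to $V_\alpha$;
2. every countable sequence of tests in $V_\alpha$ is avoided by a single point of $B_0$.

This is the usual reflection argument. For each $\beta<\omega_2$, the reals of $V_\beta$ are represented by $\aleph_1$ names. For each of them, fix a maximal antichain deciding whether it belongs to $\dot B$. Using (3), also fix a name for a point of $\dot B$ that avoids the sequence of tests it codes, if it codes one.

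By the chain condition, all these antichains and names involve only conditions from some $\mathbb P_{f(\beta)}$, with $f(\beta)<\omega_2$. Take $\alpha$ of cofinality $\omega_1$, closed under $f$, and large enough that the scheme is in $V_\alpha$. Every real of $V_\alpha$ appears at an earlier stage. So $B_0$ can be read off from $G_\alpha$ and the antichains, and both properties hold.

Since $V_\alpha$ satisfies CH, $|B_0|\le\aleph_1$. By Proposition 8 and the preservation theorem, $V[G]$ is a generic extension of $V_\alpha$ by a forcing that is preserving for our scheme.

Work in $V_\alpha$. Suppose that a condition $p$ of this forcing forces that $\dot U$ is a test avoided by no point of $B_0$. Take a countable $N$ containing $p$ and $\dot U$. By property 2, some $y\in B_0$ covers $N$. Some $q\le p$ then forces that $y$ covers the generic extension of $N$, and hence that $y$ avoids $\dot U$. This is a contradiction. ∎

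By Proposition 4, $V[G]$ satisfies TS. This proves Theorem 2 and, by Section 2, Theorem 1.

## References

[B1] J. Bourgain, On the Erdős–Volkmann and Katz–Tao ring conjectures, *Geom. Funct. Anal.* 13 (2003), 334–365.

[B2] J. Bourgain, The discretized sum-product and projection theorems, *J. Anal. Math.* 112 (2010), 193–236.

[BJ] T. Bartoszyński and H. Judah, *Set Theory: On the Structure of the Real Line*, A K Peters, 1995.

[Bl] T. F. Bloom, Erdős Problem #1154, erdosproblems.com/1154.

[CKM] M. A. Cardona, L. D. Klausner and D. A. Mejía, Continuum many different things: localisation, anti-localisation and Yorioka ideals, *Ann. Pure Appl. Logic* 175 (2024).

[EM] G. A. Edgar and C. Miller, Borel subrings of the reals, *Proc. Amer. Math. Soc.* 131 (2003), 1121–1129.

[Er] P. Erdős, Some remarks on subgroups of real numbers, *Colloq. Math.* 42 (1979), 119–120.

[EV] P. Erdős and B. Volkmann, Additive Gruppen mit vorgegebener Hausdorffscher Dimension, *J. Reine Angew. Math.* 221 (1966), 203–208.

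[GK] M. Goldstern and J. Kellner, New reals: can live with them, can live without them, *Math. Log. Q.* 52 (2006); arXiv:math/0505471.

[He] W. He, Orthogonal projections of discretized sets, *J. Fractal Geom.* 7 (2020); arXiv:1710.00795.

[KW] D. J. Kleitman and K. J. Winston, On the number of graphs without 4-cycles, *Discrete Math.* 41 (1982), 167–172.

[Mar] J. M. Marstrand, The dimension of Cartesian product sets, *Proc. Cambridge Philos. Soc.* 50 (1954), 198–202.

[Mau] R. D. Mauldin, Subfields of $\mathbb R$ with arbitrary Hausdorff dimension, *Math. Proc. Cambridge Philos. Soc.* 161 (2016).

[Sh] S. Shelah, *Proper and Improper Forcing*, 2nd ed., Springer, 1998.

[Shm] P. Shmerkin, A nonlinear version of Bourgain's projection theorem, arXiv:2003.01636.

[W1] Y. Wang, A zero–one law for subrings of the reals closed under binary interleaving, arXiv:2608.18955.

[W2] Y. Wang, Coanalytic subfields and bases of prescribed dimension, arXiv:2610.09707.

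[Z] M. Zimand, Two sources are better than one for increasing the Kolmogorov complexity of infinite sequences, arXiv preprint, 2007.
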